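\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tri}{\triangle}
\newcommand{\pauli}{\boldsymbol{\sigma}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\no}{\boldsymbol{n}}
\newcommand{\wn}[1]{\|#1\|_{W}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[GUE statistics for Dirac operators]{GUE statistics for Dirac operators with infinite mass boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
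We consider the massless Dirac operator with infinite mass boundary conditions on a Sinai billiard, obtained by removing many small discs at random from an equilateral triangle. We show that, in a high energy limit in which the discs shrink, the eigenvalues of a single typical billiard have the local statistics of the Gaussian unitary ensemble. This is the behaviour that Berry and Mondragon predicted for chaotic domains.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded domain and let $T=-i\pauli\cdot\nabla$, where $\pauli=(\sigma_1,\sigma_2)$ and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. The infinite mass boundary condition for $T$ reads
\begin{equation}\label{bc}
\pauli\cdot\bt\,\varphi=\varphi\quad\text{on }\partial\Omega ,
\end{equation}
where $\bt$ is the unit tangent having $\Omega$ on its left. Berry and Mondragon \cite{BM} introduced it in 1987 in order to break time reversal symmetry without a magnetic field. In line with the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, they predicted that the eigenvalues of a chaotic domain without symmetries are locally distributed like those of the Gaussian unitary ensemble (GUE), and they confirmed this numerically. The prediction was later used to interpret measurements on graphene quantum dots \cite{Pon}.

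The operator itself is by now well understood. It is self-adjoint on smooth domains \cite{BFSV}. Stockmeyer and Vugalter \cite{SV} proved that it is the limit of Dirac operators with a large mass outside $\Omega$; see \cite{BCLS,BKMP} for resolvent convergence and non-smooth domains. Its lowest positive eigenvalue is studied in \cite{BFSV2,AQ}. However, we know of no proof of GUE statistics for any domain or ensemble of domains.

The closest rigorous result we know is due to Valk\'o and Vir\'ag \cite{VV}. They obtain the statistics of the orthogonal ensemble for a lattice Schr\"odinger operator with a weak random potential on suitable long, thin boxes. Spacings for one point scatterer on a torus are studied in \cite{RU}. In the physics literature, the onset of random matrix statistics in weakly disordered integrable systems is discussed in \cite{AG}, and it was observed numerically for triangular graphene flakes in \cite{Ry}.

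Our main result, Theorem \ref{main}, establishes the law of Berry and Mondragon for a sequence of random Sinai billiards. There is no potential, and only the domain is random.

\subsection{Definitions and main result}
We write $H_\Omega$ for $T$ acting on the spinors in $H^1(\Omega,\C^2)$ that satisfy \eqref{bc}. The scalar products of $\C^2$ and $L^2$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$, antilinear in the first entry.

Let $\tri$ be an open equilateral triangle of side one with a vertex at the origin. Fix $0<a\le1/3$ and $-2a\le\delta\le a/70$. For a large energy $\Lambda$ we put
\[
r=\Lambda^{-1-a},\qquad n=\lfloor\Lambda^{2a+\delta}\rfloor,\qquad
\Omega=\tri\setminus\bigcup_{i=1}^n\overline{B_r(y_i)},
\]
where $y_1,\dots,y_n$ are independent and uniformly distributed in $\tri$. With probability tending to one,
\begin{equation}\label{sep}
|y_i-y_l|\ge\Lambda^{-9/10}\quad(i\ne l),\qquad \operatorname{dist}(y_i,\partial\tri)\ge\Lambda^{-9/10},
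\end{equation}
and we consider $H_\Omega$ only on this event. The billiard flow in $\Omega$ is then a finite quotient of a dispersing billiard on a torus, hence ergodic and mixing \cite{Si}. The operator $H_\Omega$ is self-adjoint with discrete spectrum (see Section \ref{sectri}). We denote its non-negative eigenvalues by $\lambda_1\le\lambda_2\le\dots$ and set $\mathcal N(\lambda)=\#\{k:\lambda_k<\lambda\}$. The Weyl density of levels at energy $E$ is
\[
\rho=\rho(E)=|\tri|E/2\pi .
\]

The bulk limit of the GUE is the sine process, that is, the determinantal point process with kernel $K_{\sin}(x,y)=\sin\pi(x-y)/\pi(x-y)$. Let $\mathcal E(s)$ be the probability that it has no point in $[0,s]$. Then $\mathcal E''$ is the density of the GUE spacing distribution.

\begin{theorem}[GUE statistics]\label{main}
Let $0<\delta\le a/70$ and let $f\ge0$ be continuous with compact support. Then, as $\Lambda\to\infty$,
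\begin{equation}\label{mainlim}
\int_0^\Lambda\exp\Big(-\sum_kf\big(\rho(E)(\lambda_k-E)\big)\Big)\frac{2E\,dE}{\Lambda^2}
\;\longrightarrow\;\det\big(1-(1-e^{-f})K_{\sin}\big)
\end{equation}
in probability. In other words, the rescaled spectrum of one typical domain, seen from a random energy, converges in law to the sine process. If $\delta<0$, the left side of \eqref{mainlim} tends to $1$ in probability.
\end{theorem}

\begin{corollary}[Level spacings]\label{spacing}
Let $u_k=|\tri|\lambda_k^2/4\pi$. If $0<\delta\le a/70$, then for every $s>0$
\[
\frac{\#\{k<\mathcal N(\Lambda):u_{k+1}-u_k>s\}}{\mathcal N(\Lambda)}\longrightarrow\int_s^\infty\mathcal E''(s')\,ds'
\]
in probability. If $\delta<0$, the limit is $0$.
\end{corollary}

\begin{remark}
(i) No average over domains is taken in these statements. In particular, they hold along deterministic sequences of Sinai billiards.\\
(ii) Since $n(\Lambda r)^2\approx\Lambda^\delta$, GUE statistics set in at $n=(\Lambda r)^{-2}$ discs, up to a factor $\Lambda^{o(1)}$. The bound $\delta\le a/70$ comes from our method and is not optimized.\\
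(iii) The discs depend on $\Lambda$ and are smaller than the wavelength, though by an arbitrarily small power. The conjecture for one fixed chaotic domain is not proved here.
\end{remark}

The proof goes as follows. The eigenfunctions of $H_\tri$ are sums of at most six plane waves, and a small disc acts on them like a point mass of size $2\pi r$. In Section \ref{sectri} we compute the covariance of the resulting matrix elements in a typical narrow energy window (Lemma \ref{cov}). It is that of the GUE, apart from one entry in each row. The correlations that would lead to the orthogonal ensemble cancel because \eqref{bc} is not invariant under time reversal.

In Section \ref{secom} we reduce $H_\Omega$ exactly to a finite matrix (Lemma \ref{exact}). We then show that the levels outside the window only translate the spectrum, up to errors smaller than the mean spacing (Proposition \ref{red}). In Section \ref{secproof} we replace what remains by a diagonal matrix plus a Gaussian one, a model of Rosenzweig--Porter type \cite{RP}, and deduce the sine process. Two typical windows give independent Gaussian matrices, which yields convergence in probability.

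Throughout, $A\lesssim B$ means $|A|\le CB$, and $A\prec B$ or $A=O_\prec(B)$ means $|A|\le C_\varepsilon\Lambda^\varepsilon B$ for every $\varepsilon>0$. For random $A$ the bound is required with probability tending to one. It suffices to treat energies $E\in[\varepsilon_0\Lambda,\Lambda]$ for an arbitrary fixed $\varepsilon_0>0$, and all estimates are uniform in this range. Unless stated otherwise, $\delta>0$. We use the parameters
\begin{equation}\label{par}
\alpha=\Lambda r,\quad g=\Lambda^{\delta/2},\quad N=g^{24};\qquad n\alpha^2\approx g^2,\quad g^{140}\le\alpha^{-1}\le\Lambda^{1/3}.
\end{equation}
The symbol $\Ex_y$ denotes the mean over $y\in\tri$.

\section{Properties of $H_\tri$}\label{sectri}
The triangle is explicitly solvable \cite{Ga}. We derive the solution in the form we need. Let $s_1,s_2,s_3$ be the reflections in the sides of $\tri$ and let $\bt_1,\bt_2,\bt_3$ be the tangents. The $s_i$ generate a group $\mathcal W=Q\rtimes\mathcal W_0$, where $Q$ is a lattice of translations and $\mathcal W_0\subset O(2)$ is dihedral of order six. The torus $\R^2/Q$ consists of six copies of $\tri$. On the dual lattice $Q^*$, the squared length is $\frac{16\pi^2}{9}(l^2+lm+m^2)$ in integer coordinates $l,m$.

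Since $\bt_1+\bt_2+\bt_3=0$, we have $(\pauli\cdot\bt_i)(\pauli\cdot\bt_j)(\pauli\cdot\bt_i)=\pauli\cdot\bt_k$ for distinct $i,j,k$. Hence $U(s_i)=\pauli\cdot\bt_i$ defines a unitary representation of $\mathcal W$ that is trivial on $Q$. We call a spinor equivariant if $\varphi(wx)=U(w)\varphi(x)$ for all $w\in\mathcal W$. This property is preserved by $T$, and \eqref{bc} says exactly that the equivariant extension of $\varphi\in H^1(\tri,\C^2)$ has no jumps.

Thus $H_\tri$ is the restriction to equivariant spinors of $T$ on the torus. In the same way, $H_\Omega$ is the equivariant part of a Dirac operator on the torus with $6n$ discs removed. It is self-adjoint by \cite{BFSV} and a partition of unity, and its resolvent is compact.

\begin{proposition}\label{basis}
The operator $H_\tri$ has an orthogonal basis of eigenfunctions
\begin{equation}\label{psi}
\psi_j(x)=|O_j|^{-1/2}\sum_{p\in O_j}\chi_{j,p}\,e^{ip\cdot x},\qquad
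\pauli\cdot p\,\chi_{j,p}=E_j\chi_{j,p},\quad|\chi_{j,p}|=1,
\end{equation}
with eigenvalues $E_j$ and $\Ex_y|\psi_j(y)|^2=1$. Here $O_j$ is a $\mathcal W_0$-orbit in $Q^*\setminus\{0\}$ and $\chi_{j,wp}=U(w)\chi_{j,p}$. The index $j$ is determined by $O_j$ and the sign of $E_j$. The multiplicity of $\lambda\ne0$ is $\frac16\#\{p\in Q^*:|p|=|\lambda|\}$.
\end{proposition}
\begin{proof}
We average the plane waves on the torus over $\mathcal W_0$. No non-zero constant spinor is equivariant. An orbit of size six gives one eigenfunction for each sign of the energy. An orbit of size three contains a multiple $c\,\bt_1$, whose spinor must be fixed by $\pauli\cdot\bt_1$. So it gives exactly one eigenfunction, with eigenvalue $c$. These orbits come in pairs $\pm c$.
\end{proof}

From now on, indices are restricted to $|E_j|\le3\Lambda$. Given $E$, we set $d_j=\rho(E)(E_j-E)$. We call $j$ \emph{near} if $|d_j|\le N$ and \emph{far} otherwise. By the divisor bound for the form $l^2+lm+m^2$, an interval of length one contains $O_\prec(1)$ of the $d_j$. Therefore, uniformly in $s\in\R$,
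\begin{equation}\label{sums}
\sum_j\frac1{1+|d_j-s|}\prec1,\qquad\sum_{j\text{ far}}d_j^{-2}\prec N^{-1},\qquad\#\{j\text{ near}\}\prec N .
\end{equation}
Moreover $|E_j^2-E^2|\lesssim|d_j|$, and for $s\ge1$ a straight line $\ell$ contains $O(\sqrt s)$ points $p\in Q^*$ with $||p|^2-E^2|\le s$. Summing dyadically, we get
\begin{equation}\label{line}
\sum_{j\text{ far},\ O_j\cap\ell\ne\emptyset}|d_j|^{-1}\lesssim N^{-1/2}.
\end{equation}

\subsection{Regular energies}
Let $\mathcal P_E$ be the union of the $O_j$ with $j$ near. We call $E$ \emph{regular} if the following three conditions hold.
\begin{itemize}
\item[(R1)] No $p\in\mathcal P_E$ is parallel or orthogonal to a side of $\tri$.
\item[(R2)] Distinct points of $\mathcal P_E$ have distance at least $\Lambda^{1/4}$.
\item[(R3)] If $|z|\le g^{2+1/20}$ and $\Im z\ge g^{2-1/20}$, then
\[
\Big|\sum_{j\text{ near}}\frac1{d_j-z}-i\pi\Big|\le g^{-1/20}.
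\]
\end{itemize}
A pair $(E,E')$ is \emph{regular} if both energies are, and if $\mathcal P_E-\mathcal P_E$ and $\mathcal P_{E'}-\mathcal P_{E'}$ have only the origin in common.

\begin{lemma}\label{regular}
The proportion of regular pairs in $[\varepsilon_0\Lambda,\Lambda]^2$ tends to one.
\end{lemma}
\begin{proof}
A given $p$ belongs to $\mathcal P_E$ for a proportion $O(N/\Lambda^2)$ of the energies. Hence (R1) fails for a proportion $O(N/\Lambda)$.

Fix $\xi\in Q^*\setminus\{0\}$. If $p$ and $p-\xi$ lie in the same set $\mathcal P_E$, then $2p\cdot\xi-|\xi|^2=O(N)$. This confines $p$ to $O(N)$ lines, hence to $O(N\Lambda)$ points. So $\xi\in\mathcal P_E-\mathcal P_E$ for a proportion $O(N^2/\Lambda)$ of the energies. Summing over $|\xi|\le\Lambda^{1/4}$, we see that (R2) fails for a proportion $O(N^2\Lambda^{-1/2})$. Summing over the non-zero $\xi\in\mathcal P_{E'}-\mathcal P_{E'}$, we see that the condition on pairs fails for a proportion $O_\prec(N^4/\Lambda)$. These quantities tend to zero by \eqref{par}. Condition (R3) is treated in Appendix \ref{appA}.
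\end{proof}

Let $E$ be regular. By (R1), each near $j$ has $|O_j|=6$, and there is a near index $\bar\jmath\ne j$ with $O_{\bar\jmath}=-O_j$. We define the Hermitian matrix
\[
F_{jk}(y)=\big(\psi_j(y),\sigma_3\psi_k(y)\big),\qquad j,k\text{ near}.
\]

\begin{lemma}\label{cov}
For regular $E$ we have
\[
\Ex_y\,F_{jk}\overline{F_{lm}}=\delta_{jl}\delta_{km}\cdot
\begin{cases}1/2,&k\ne\bar\jmath,\\1/3,&k=\bar\jmath.\end{cases}
\]
If $(E,E')$ is regular and $F'$ is the matrix belonging to $E'$, then $\Ex_yF_{jk}\overline{F'_{lm}}=0$.
\end{lemma}
\begin{proof}
We start from a version of Zygmund's observation on chords of a circle \cite{Zy}: for points of $\mathcal P_E$,
\begin{equation}\label{chord}
q-p=q'-p'\ne0\quad\Longrightarrow\quad(p',q')=(p,q)\ \text{ or }\ (p',q')=(-q,-p).
\end{equation}
Indeed, let $\xi=q-p$, so that $|\xi|\ge\Lambda^{1/4}$. The components of $q$ and $q'$ along $\xi$ are both $|\xi|/2+O(N/|\xi|)$, and $|q|^2-|q'|^2=O(N)$. Hence their components orthogonal to $\xi$ agree up to a sign and an error $O(\sqrt N)$. So $q'$ lies within $O(\sqrt N)$ of $q$ or of $\xi-q=-p$, and (R2) gives \eqref{chord}.

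We write $\chi_p=\chi_{j,p}$ and $c(p,q)=(\chi_p,\sigma_3\chi_q)$. Then
\[
F_{jk}(y)=\frac16\sum_{p\in O_j,\,q\in O_k}c(p,q)e^{i(q-p)\cdot y},\qquad
|c(p,q)|^2=\frac12\Big(1-\frac{p\cdot q}{|p||q|}\Big).
\]
In particular $c(p,p)=0$. Since $F_{jk}(wy)=\det(w)F_{jk}(y)$, a product of two entries has the same mean on $\tri$ as on the torus. Parseval's identity now gives the last assertion.

The time reversal $\Theta\chi=i\sigma_2\overline\chi$ anticommutes with each Pauli matrix, and $\Theta^2=-1$. Hence $\chi_{-p}=\epsilon_p\Theta\chi_p$ with $|\epsilon_p|=1$, and
\begin{equation}\label{eps}
\epsilon_{wp}=\det(w)\,\epsilon_p,\qquad\epsilon_{-p}=-\epsilon_p,\qquad c(-q,-p)=-\epsilon_p\overline{\epsilon_q}\,c(p,q).
\end{equation}
By \eqref{chord} and Parseval's identity,
\[
\Ex_yF_{jk}\overline{F_{lm}}=\frac1{36}\sum_{p\in O_j,\,q\in O_k}|c(p,q)|^2
\Big(\delta_{jl}\delta_{km}-\delta_{l\bar k}\,\delta_{m\bar\jmath}\,\mathbf 1_{q\ne-p}\,\overline{\epsilon_p}\epsilon_q\Big).
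\]
The orbit $O_k$ splits into two orbits of the rotation by $2\pi/3$. For fixed $p$, the sum of $|c(p,q)|^2$ over either of them is $3/2$. So the first term contributes $\frac12\delta_{jl}\delta_{km}$. By \eqref{eps}, $\epsilon_q$ takes opposite constant values on these two orbits, whence
\begin{equation}\label{cancel}
\sum_{p\in O_j,\,q\in O_k}|c(p,q)|^2\,\overline{\epsilon_p}\epsilon_q=0 .
\end{equation}
This settles the case $k\ne\bar\jmath$. If $k=\bar\jmath$, the six omitted terms with $q=-p$ are each equal to $-1$, and we obtain $\frac12-\frac16=\frac13$.
\end{proof}

\begin{remark}
The symmetry class is decided by \eqref{cancel}. The factor $\det w$ in \eqref{eps}, which causes the cancellation, expresses that $\Theta$ reverses the sign in \eqref{bc}.
\end{remark}

\section{Properties of $H_\Omega$}\label{secom}
For a Hermitian matrix $A$, let $\nu(A;s)$ be the number of its eigenvalues below $s$. We first express $\mathcal N$ through such a counting function.

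Fix an even $\kappa\in C_0^\infty((-3,3),[0,1])$ with $\kappa=1$ on $[-2,2]$. Put $K=\kappa(T/\Lambda)$, $\kappa_j=\kappa(E_j/\Lambda)$ and
\[
R_\lambda=(1-K^2)(T-\lambda)^{-1},\qquad0\le\lambda\le3\Lambda/2 .
\]
On the plane, $R_\lambda$ has the smooth symbol $(1-\kappa^2(|p|/\Lambda))(\pauli\cdot p+\lambda)/(|p|^2-\lambda^2)$. Its kernel is therefore $O(\Lambda(\Lambda|x|)^{-m})$ for $\Lambda|x|\ge1$ and every $m$. Let $R^0(x)=i\pauli\cdot x/(2\pi|x|^2)$ be the kernel of $T^{-1}$. The two symbols differ by a term of order $-2$, so for $\Lambda|x|\le1$
\begin{equation}\label{kern}
\Lambda^{-1}|R_\lambda(x)-R^0(x)|+|\partial_\lambda R_\lambda(x)|\lesssim\log\frac2{\Lambda|x|}.
\end{equation}

On $L^2(\partial B_r(0),\C^2)$ we consider the self-adjoint operators $S_\lambda=\frac12\sigma_3+R_\lambda$ and $S^0=\frac12\sigma_3+R^0$, with the kernels acting as principal values. By Cauchy's formula, $R^0$ acts as $\pm\frac12\sigma_2$ on the span of $(e^{im\theta},0)$ and $(0,e^{i(m+1)\theta})$. Hence $(S^0)^{-1}=2S^0$. Since $R^0$ is odd, constant spinors satisfy
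\begin{equation}\label{mass}
\langle\chi,(S^0)^{-1}\chi'\rangle=2\pi r\,(\chi,\sigma_3\chi').
\end{equation}
From \eqref{kern} we get
\begin{equation}\label{Sest}
\|S_\lambda-S^0\|\prec\alpha,\qquad\|\partial_\lambda S_\lambda\|\prec r .
\end{equation}

Let $\Gamma$ be the union of the $n$ circles. On $\tri$, the operator $R_\lambda$ has the kernel $\sum_{w\in\mathcal W}R_\lambda(x-wx')U(w)$. We use this kernel to define $\mathcal S_\lambda=\frac12\sigma_3+R_\lambda$ on $L^2(\Gamma,\C^2)$. By \eqref{sep},
\begin{equation}\label{block}
\big\|\mathcal S_\lambda-S_\lambda\oplus\dots\oplus S_\lambda\big\|\lesssim\Lambda^{-10}.
\end{equation}
In particular, $\mathcal S_\lambda^{-1}$ is uniformly bounded. Finally, let $\mathcal H\subset L^2(\tri,\C^2)$ be the span of the $\psi_j$ with $|E_j|\le3\Lambda$, and define on $\mathcal H$
\[
Bc=(Kc)|_\Gamma,\qquad M_\lambda=H_\tri+B^*\mathcal S_\lambda^{-1}B .
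\]

\begin{lemma}\label{exact}
For large $\Lambda$ and $0\le\lambda\le3\Lambda/2$ we have $\mathcal N(\lambda)=\nu(M_\lambda;\lambda)-\nu(M_0;0)$. Moreover,
\begin{equation}\label{weyl}
\mathcal N(\Lambda)=|\tri|\Lambda^2/4\pi+o(\Lambda^2).
\end{equation}
\end{lemma}
\begin{proof}
We regard the boundary condition on $\Gamma$ as a confining shell interaction, an idea taken from \cite{AMV}. Let $\no$ be the normal pointing out of the discs, and let $\psi_+$ and $\psi_-$ be the traces from outside and inside. For $\psi$ piecewise in $H^1$, consider the system
\begin{equation}\label{shell}
(H_\tri-\lambda)\psi=-\phi\,\delta_\Gamma,\qquad\phi=\sigma_3(\psi_++\psi_-).
\end{equation}
The first equation is understood on the torus, after equivariant extension. It contains the jump relation $\phi=i\pauli\cdot\no(\psi_+-\psi_-)$. With the Hermitian involution $I=i\sigma_3\pauli\cdot\no$, the second equation thus becomes $(I-1)\psi_+=(I+1)\psi_-$. The two sides are orthogonal, so both vanish. These are the conditions \eqref{bc} for $\Omega$ and for the discs. A disc of radius $r$ has no eigenvalue of modulus below $\sqrt2/r$ \cite{BFSV2}. Hence the solutions of \eqref{shell} are exactly the elements of $\ker(H_\Omega-\lambda)$, extended by zero.

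Given a solution, put $c=K\psi$. Then
\[
(H_\tri-\lambda)c=-B^*\phi,\qquad\psi=Kc-R_\lambda(\phi\,\delta_\Gamma).
\]
The mean of the two traces of a layer potential is its principal value. So the second equation in \eqref{shell} reads $Bc=\mathcal S_\lambda\phi$, and $M_\lambda c=\lambda c$. Conversely, let $M_\lambda c=\lambda c$ and put $\phi=\mathcal S_\lambda^{-1}Bc$. Then $\phi\in H^{1/2}(\Gamma)$, because $\mathcal S_\lambda-\bigoplus S^0$ maps $L^2$ to $H^{1/2}$ and $(S^0)^{-1}$ preserves $H^{1/2}$. The formula for $\psi$ therefore defines a solution of \eqref{shell}, and $K\psi=c$. This shows that
\[
\dim\ker(H_\Omega-\lambda)=\dim\ker(M_\lambda-\lambda).
\]
Since $\partial_\lambda R_\lambda\ge0$, the matrix $M_\lambda$ is non-increasing in $\lambda$. Each eigenvalue of $M_\lambda-\lambda$ is thus continuous and strictly decreasing, and the counting formula follows.

The trace norm of $M_\lambda-H_\tri$ is at most $C\|B\|_\HS^2\lesssim nr\Lambda^2=o(\Lambda^2)$. So this matrix is the sum of one of rank $o(\Lambda^2)$ and one of norm at most $1$. Now \eqref{weyl} follows from Proposition \ref{basis}.
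\end{proof}

\subsection{Elimination of the far levels}
We write matrices in the orthonormal basis $|\tri|^{-1/2}\psi_j$. Let $D=\operatorname{diag}(d_j)$, let $P$ be the projection onto the near indices, and let $P^\perp=1-P$. For $\omega\ge1$ we put
\[
W=\omega+|D|,\qquad\wn Z=\|W^{-1/2}ZW^{-1/2}\|.
\]
By \eqref{sums},
\begin{equation}\label{entry}
\wn Z\le\|W^{-1/2}ZW^{-1/2}\|_\HS\prec\max_{j,k}|Z_{jk}|.
\end{equation}
The next lemma holds both on $\mathcal H$ and on $P\mathcal H$.

\begin{lemma}\label{pert}
Let $V,Z$ be Hermitian with $\wn V\le1/4$ and $3\omega\wn Z<\varepsilon\le\omega/4$. Then, for $|s|\le\omega/4$,
\[
\nu(D+V;s-\varepsilon)\le\nu(D+V+Z;s)\le\nu(D+V;s+\varepsilon).
\]
\end{lemma}
\begin{proof}
Let $c$ be a unit eigenvector of $D+V+\theta Z$, $0\le\theta\le1$, whose eigenvalue satisfies $|\mu|\le\omega/2$. Pairing the eigenvalue equation with $\operatorname{sgn}(D)c$ gives $\langle c,|D|c\rangle\le\omega/2+\frac12\langle c,Wc\rangle$. Hence $\langle c,Wc\rangle\le3\omega$, and $|d\mu/d\theta|\le3\omega\wn Z$ along each analytic branch. A branch that meets $s$ therefore stays in $(s-\varepsilon,s+\varepsilon)$.
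\end{proof}

We choose $\omega=g^3$ and call $Z$ \emph{negligible} if $\wn Z=o(g^{-3})$. Let $\lambda=E+s/\rho$ with $s$ bounded. We have $\rho\|BW^{-1/2}\|^2_\HS\prec n\alpha$. By \eqref{Sest} and \eqref{block}, replacing $\mathcal S_\lambda$ by $\bigoplus S_E$ changes $\rho M_\lambda$ by $O_\prec(g^2\Lambda^{-2})$ in the norm $\wn\cdot$. Thus
\begin{equation}\label{model}
\rho(M_\lambda-E)=D+\sum_{i=1}^nV(y_i)+\text{a negligible matrix}.
\end{equation}
Here, for any $y\in\tri$,
\begin{equation}\label{Vy}
\begin{split}
V_{jk}(y)&=(|O_j||O_k|)^{-1/2}\sum_{p\in O_j,\,q\in O_k}\tau_{jk}(p,q)\,e^{i(q-p)\cdot y},\\
\tau_{jk}(p,q)&=\frac{E}{2\pi}\kappa_j\kappa_k\big\langle\chi_{j,p}e^{ip\cdot x},S_E^{-1}\chi_{k,q}e^{iq\cdot x}\big\rangle_{L^2(\partial B_r(0))}.
\end{split}
\end{equation}
From \eqref{mass} and \eqref{Sest} we obtain
\begin{equation}\label{tau}
\tau_{jk}(p,q)=Er\,\kappa_j\kappa_k\,(\chi_{j,p},\sigma_3\chi_{k,q})+O_\prec(\alpha^2).
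\end{equation}
The matrices $V(y_i)$ are defined regardless of \eqref{sep} and are independent. We split their sum as $n\overline V+\widetilde V$, where $\overline V=\Ex_yV(y)$.

\begin{lemma}\label{mean}
For regular $E$ there is a real number $m_1\prec g^2$ such that $n\overline V-m_1$ is negligible. Moreover, $\Ex_yF_{jk}(y)\lesssim1/\Lambda$.
\end{lemma}
\begin{proof}
We use the bound $\Ex_ye^{i\xi\cdot y}\lesssim(1+|\xi|)^{-1}$. It gives $\sum_k|\overline V_{jk}|^2\prec\alpha^2$ for each $j$. If $E_k<E/2$, then $W_k^{-1}\lesssim\Lambda^{-2}$. So the entries with $\min(E_j,E_k)<E/2$ contribute $O_\prec(n\alpha/\Lambda)$ to the Hilbert--Schmidt norm of $W^{-1/2}n\overline VW^{-1/2}$. This is negligible.

Now let $E_j,E_k\ge E/2$. By \eqref{psi},
\[
(E_j+E_k)(\chi_{j,p},\sigma_3\chi_{k,q})=\big(\chi_{j,p},\sigma_3\,\pauli\cdot(q-p)\chi_{k,q}\big),
\]
so $(\chi_{j,p},\sigma_3\chi_{k,q})\lesssim|q-p|/\Lambda$. This proves the bound on $\Ex_yF_{jk}$. By rotation invariance, $\tau_{jj}(p,p)=:\tau(E_j)$ depends only on $E_j$, and $\tau(E_j)\prec\alpha^2$ by \eqref{tau}. Let $\Delta_{jk}$ be the least non-zero distance between a point of $O_j$ and a point of $O_k$. Then
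\begin{equation}\label{meanentry}
\overline V_{jk}-\tau(E_j)\delta_{jk}\prec\alpha/\Lambda+\alpha^2/\Delta_{jk}.
\end{equation}
After multiplication by $n$, the first term on the right is negligible by \eqref{entry}. So is the second, because
\[
\sum_{j,k}\frac{g^4}{\Delta_{jk}^2W_jW_k}\prec g^4\big(\Lambda^{-1/2}+N^{-1}\big).
\]
Here we used (R2) if both indices are near, and $\sum_k\Delta_{jk}^{-2}\prec1$ and $W_k\ge N$ if $k$ is far.

Finally, put $m_1=n\tau(E)$. By \eqref{Vy}, $\tau$ is Lipschitz near $E$ with constant $O(\Lambda r^2)$. Hence $(n\tau(E_j)-m_1)/W_j$ is $O(g^2N/\Lambda^2)$ for near $j$ and $O_\prec(g^2/N)$ for far $j$.
\end{proof}

\begin{lemma}\label{fluct}
We have $\wn{\widetilde V}\prec g\omega^{-1/2}+\alpha$ and $\wn{P^\perp\widetilde VP^\perp}\prec gN^{-1/2}$. Moreover, there is a non-random real number $m_2\prec g^2$ such that $P\widetilde VD^{-1}P^\perp\widetilde VP-m_2P$ is negligible with probability tending to one.
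\end{lemma}
\begin{proof}
Put $Y_i=W^{-1/2}(V(y_i)-\overline V)W^{-1/2}$. Then $\|Y_i\|_\HS\prec\alpha$ by \eqref{entry}. Parseval's identity on the torus and \eqref{Vy} give $\Ex_y|(V(y)c)_j|^2\lesssim\alpha^2\|c\|^2$ for all $c$ and $j$. We multiply by $W_j^{-1}$ and sum over $j$ to find
\begin{equation}\label{var}
0\le\mathcal V:=\sum_i\Ex Y_i^2\le O_\prec(g^2)\,W^{-1}.
\end{equation}
We recall the matrix Bernstein inequality \cite{Tr}. For independent centred Hermitian $d\times d$ matrices with $\|Y_i\|\le L$ and $\|\sum\Ex Y_i^2\|\le v$, the probability that $\|\sum Y_i\|\ge u$ is at most $2d\exp(-u^2/(2v+2Lu/3))$. Applied to $Y_i$ and to $P^\perp Y_iP^\perp$, with $d\lesssim\Lambda^2$, it proves the first two claims.

Let $J=WD^{-1}P^\perp$, so that $\|J\|\le2$. Then
\[
W^{-1/2}\widetilde VD^{-1}P^\perp\widetilde VW^{-1/2}=\sum_{i,l}Y_iJY_l .
\]
By independence, \eqref{var} and \eqref{sums},
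\begin{align*}
\Ex\Big\|\sum_{i\ne l}Y_iJY_l\Big\|_\HS^2&\le2\tr(J\mathcal VJ\mathcal V)\prec g^4\tr(P^\perp W^{-2})\prec g^4/N,\\
\Ex\Big\|\sum_i\big(Y_iJY_i-\Ex Y_iJY_i\big)\Big\|_\HS^2&\prec n\alpha^4\lesssim g^2\alpha^2 .
\end{align*}
Hence we may replace $\widetilde VD^{-1}P^\perp\widetilde V$ by its expectation, which is
\[
n\,\Ex_y\big[V(y)D^{-1}P^\perp V(y)\big]-n\overline VD^{-1}P^\perp\overline V .
\]
The entrywise bounds in the previous proof give $\wn{n\overline V}\prec g^2$, so the last term is $O_\prec(g^4/n)$ in $\wn\cdot$ and negligible. By \eqref{tau}, the entries of the first term with near indices $j,k$ are
\[
n(Er)^2\,\Ex_y\big(\psi_j(y),\sigma_3G(y)\sigma_3\psi_k(y)\big)+O_\prec(g^2\alpha),\qquad
G(y)=\sum_{l\text{ far}}\frac{\kappa_l^2}{d_l}\,\psi_l(y)\psi_l(y)^* .
\]
We have $\chi_{l,p}\chi_{l,p}^*=\frac12(1+\pauli\cdot p/E_l)$, and each orbit sums to zero. So the constant Fourier coefficient of $G$ is the scalar $G_0=\frac12\sum_{l\text{ far}}\kappa_l^2/d_l\prec1$.

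A frequency $\xi\ne0$ arises only from points $p$ with $p-wp=\xi$ for some $w\in\mathcal W_0\setminus\{1\}$. These points lie on five lines, so the coefficient is $O(N^{-1/2})$ by \eqref{line}. The norms of all coefficients add up to $O_\prec(1)$. Parseval's identity gives $\Ex_y|G(y)-G_0|^2\prec N^{-1/2}$. The entries above are therefore $m_2\delta_{jk}+O_\prec(g^2N^{-1/4})$ with $m_2=n(Er)^2G_0$. Since $g^2N^{-1/4}=g^{-4}$, the claim follows from \eqref{entry}.
\end{proof}

\begin{proposition}\label{red}
Let $E$ be regular, let $m=m_1-m_2$, and define on $P\mathcal H$
\[
X_E=Er\sum_{i=1}^n\big(F(y_i)-\Ex_yF(y)\big),\qquad A_E=D+m+X_E .
\]
Let $s_0,\varepsilon>0$. With probability tending to one there is an integer $k_0$ such that
\[
\nu(A_E;s-\varepsilon)\le\mathcal N(E+s/\rho)-k_0\le\nu(A_E;s+\varepsilon),\qquad|s|\le s_0 .
\]
\end{proposition}
\begin{proof}
By \eqref{model} and Lemmas \ref{exact}--\ref{fluct}, the inequalities hold with $A=D+m_1+\widetilde V$ in place of $A_E$. On $P^\perp\mathcal H$,
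\[
W^{-1/2}P^\perp(A-s)P^\perp W^{-1/2}=J^{-1}+O_\prec(gN^{-1/2}).
\]
So the far block of $A-s$ is invertible, and it has as many negative eigenvalues as $DP^\perp$. Up to this constant, $\nu(A;s)$ is the number of negative eigenvalues of the Schur complement
\[
P(A-s)P-P\widetilde VP^\perp\big(P^\perp(A-s)P^\perp\big)^{-1}P^\perp\widetilde VP .
\]
Replacing the inverse by $D^{-1}P^\perp$ causes an error $O_\prec(gN^{-1/2})$ in $\wn\cdot$. By Lemma~\ref{fluct}, the Schur complement is thus $D+m+P\widetilde VP-s$ plus a negligible matrix, which we remove by Lemma \ref{pert}. Finally, \eqref{tau} and independence give $\Ex\|P\widetilde VP-X_E\|^2_\HS\prec N^2n\alpha^4$, which tends to zero.
\end{proof}

\section{Proof of the main theorem}\label{secproof}
By a GUE matrix of variance $t$ we mean a centred Gaussian Hermitian matrix $h$ with $\Ex h_{jk}\overline{h_{lm}}=t\delta_{jl}\delta_{km}$. Put $t=n(Er)^2/3$, which is of order $g^2$. Let $h$ and $h'$ be independent GUE matrices on $P\mathcal H$ of variances $t$ and $t/2$. Let $h''$ be obtained from $h'$ by keeping only the entries $(j,\bar\jmath)$, and set
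\[
Z_E=h+h'-h'' .
\]

\begin{lemma}\label{clt}
Let $(E,E')$ be regular. Then $(X_E,X_{E'})$ can be coupled with independent matrices $Z_E,Z_{E'}$ as above so that $\|X_E-Z_E\|+\|X_{E'}-Z_{E'}\|\to0$ in probability.
\end{lemma}
\begin{proof}
We use Yurinskii's coupling \cite[Chapter 10]{Po}. Let $\xi_i$ be independent centred vectors in $\R^d$, let $u>0$, and put $\beta=du^{-3}\sum\Ex|\xi_i|^3$. Then there is a centred Gaussian vector, with the covariance of $\sum\xi_i$, that lies within $3u$ of $\sum\xi_i$ except with probability $C\beta(1+|\log\beta|/d)$.

For the pair $(X_E,X_{E'})$ we have $d\prec N^2$ and $|\xi_i|\prec N\alpha$. So $\beta\prec g^{122}\alpha u^{-3}$, which tends to zero by \eqref{par} for $u=1/g$. We add to the Gaussian vector an independent standard normal multiple of $\sqrt n\,r(E\,\Ex_yF,E'\,\Ex_yF')$. By Lemma \ref{mean}, this term has norm $O_\prec(gN/\Lambda)$. The covariance of the result is given by the uncentred second moments. By Lemma \ref{cov}, it is the covariance of two independent matrices $Z_E$ and $Z_{E'}$.
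\end{proof}

\begin{lemma}\label{locallaw}
Let $E$ be regular and let $A=D+m+h'-h''$ on $P\mathcal H$. For each $\zeta$ with $\Im\zeta>0$ we have $\tr(A-t\zeta)^{-1}\to i\pi$ in probability.
\end{lemma}
\begin{proof}
Put $z=t\zeta$, $G=(D+m+h'-z)^{-1}$ and $\gamma=\Ex\tr G$. Then $\Im\gamma>0$. Let $G_*=(D+m-z-t\gamma/2)^{-1}$. By \eqref{sums}, $\tr G_*\prec1$ and $\|G_*\|^2_\HS\prec1/t$. Gaussian integration by parts gives $\Ex h'G=-\frac t2\Ex[(\tr G)G]$, and hence
\[
\gamma=\tr G_*+\tfrac t2\,\Ex\big[(\tr G-\gamma)\tr(G_*G)\big].
\]
We have $\|G\|\lesssim1/t$ and $\|G\|^2_\HS=\Im\tr G/\Im z$. The Gaussian Poincar\'e inequality yields
\[
\Var\tr G\lesssim t\,\Ex\|G^2\|_\HS^2\lesssim t^{-2}|\gamma|,\qquad
\Var\tr(G_*G)\lesssim t\,\Ex\|GG_*G\|_\HS^2\prec t^{-4}.
\]
So $\gamma=\tr G_*+O_\prec(t^{-2}|\gamma|^{1/2})$, which first shows that $\gamma\prec1$. Then (R3) applies at the point $z-m+t\gamma/2$ and gives $\gamma\to i\pi$. Hence $\tr G\to i\pi$ in probability. Finally, $h''$ consists of $2\times2$ blocks, so $\|h''\|\prec g$. By the resolvent identity it changes the trace by $O(\|h''\|\|G\|_\HS^2)=O_\prec(1/g)$.
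\end{proof}

The last ingredient is a variant of known results on deformed GUE matrices \cite{Jo,CNV}. Since the hypothesis is in a form adapted to Lemma \ref{locallaw}, we include the proof in Appendix \ref{appB}.

\begin{lemma}\label{sine}
Consider a sequence of Hermitian $d\times d$ matrices $A$ and numbers $t\to\infty$ with $d\le t^C$. Assume that $\tr(A-t\zeta)^{-1}\to i\pi$ for all $\zeta$ in a dense subset of the upper half plane. If $h$ is a GUE matrix of variance $t$, then the eigenvalues of $A+h$ converge in law to the sine process.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta>0$. Denote the exponential in \eqref{mainlim} by $\Phi(E)$ and the determinant by $\Phi_0$. The latter is the Laplace functional of the sine process at $f$.

Take any sequence of regular pairs $(E,E')$. We condition on $h'$ and apply Lemmas \ref{locallaw} and \ref{sine}, passing to almost surely convergent subsequences. This shows that the eigenvalues of $D+m+Z_E$ converge in law to the sine process, and likewise for $E'$. By Lemma \ref{clt} and Proposition \ref{red}, the rescaled spectra of $H_\Omega$ around $E$ and $E'$ converge jointly to two independent sine processes. Hence
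\[
\Ex\big[(\Phi(E)-\Phi_0)(\Phi(E')-\Phi_0)\big]\to0
\]
uniformly over regular pairs. We integrate over $E$ and $E'$, use $0\le\Phi\le1$ and Lemma~\ref{regular}, and let $\varepsilon_0\to0$. This proves \eqref{mainlim} in mean square.

Now let $\delta<0$, so that $g$ is a negative power of $\Lambda$, and let $\omega$ be a large constant. Lemma \ref{exact} and the first bound in Lemma \ref{fluct} hold unchanged, and the error in \eqref{model} is $o(1)$ in $\wn\cdot$. The proof of Lemma \ref{mean} up to \eqref{meanentry} does not use regularity and gives $\wn{n\overline V}\prec g^2+n\alpha/\Lambda$. Hence $\wn{\rho(M_\lambda-E)-D}\to0$ in probability. By Lemma \ref{pert}, the rescaled eigenvalues in a bounded interval lie within $o(1)$ of the $d_j$. The integers $l^2+lm+m^2$ have density zero, since each prime congruent to $2$ modulo $3$ divides them to an even power. So, outside a vanishing proportion of energies, no $d_j$ lies within distance one of the support of $f$. For such energies $\Phi(E)=1$ with probability tending to one.
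\end{proof}

\begin{proof}[Proof of Corollary \ref{spacing}]
Let $\delta>0$ and $L=|\tri|\Lambda^2/4\pi$. Under the measure $2E\,dE/\Lambda^2$, the variable $u=|\tri|E^2/4\pi$ is uniform on $[0,L]$. We apply Theorem~\ref{main} to a countable dense set of functions $f$. Every subsequence then has a further subsequence along which, almost surely, the points $u_k-u$ converge in law to the sine process. Let $\ell_k$ be the lengths of the intervals into which the $u_k$ cut $[0,L]$. Convergence of the gap probabilities means that
\[
L^{-1}\sum_k(\ell_k-s)_+\to\mathcal E(s),\qquad s>0 .
\]
These functions are convex in $s$, so their one-sided derivatives converge too. Thus $L^{-1}\#\{k:\ell_k>s\}\to-\mathcal E'(s)$, and \eqref{weyl} completes the proof. For $\delta<0$ the same argument applies with $\mathcal E$ replaced by $1$.
\end{proof}

\appendix
\section{Lattice points in thin annuli}\label{appA}
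We show that (R3) holds for most energies. Choose a non-negative $b\in C_0^\infty(\R)$ whose integer translates sum to one. Put $c=|\tri|/4\pi$ and
\[
\Delta(u)=\sum_{E_j>0}b\Big(\frac{cE_j^2-u}{g}\Big)-g .
\]
We claim that the mean of $|\Delta(cE^2)|^2$ over $E\in[\varepsilon_0\Lambda/2,2\Lambda]$ is $O_\prec(g)$. By Proposition~\ref{basis} and Poisson summation,
\[
\Delta(cE^2)=g\sum_{v\in Q\setminus\{0\}}\int b(s)\,J_0\big(|v|\sqrt{E^2+gs/c}\,\big)\,ds .
\]
The function summed over $Q^*$ has derivatives of order $k$ of size $O((\Lambda/g)^k)$. So the terms with $|v|>L:=\Lambda^{1+\varepsilon}/g$ contribute $O(1)$. In the others we insert $J_0(z)=(2/\pi z)^{1/2}\cos(z-\pi/4)+O(z^{-3/2})$ and obtain
\[
\Delta(cE^2)=g\Lambda^{-1/2}\Re\sum_{0<|v|\le L}|v|^{-1/2}e^{iE|v|}b_v(E)+O(1),\qquad|b_v|+\Lambda|b_v'|\lesssim\Lambda^\varepsilon .
\]
The numbers $|v|^2$ are integers, each taken $O_\prec(1)$ times. After one integration by parts in $E$, the mean square of the main term is at most
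\[
\Lambda^{C\varepsilon}\,\frac{g^2}{\Lambda}\sum_{1\le l,l'\le L^2}\frac{(ll')^{-1/4}}{1+\Lambda|\sqrt l-\sqrt{l'}|}
\lesssim\Lambda^{C\varepsilon}\,\frac{g^2}{\Lambda}\,L\log\Lambda .
\]
Here we used that $\Lambda|\sqrt l-\sqrt{l'}|\ge|l-l'|/2$ when $\varepsilon$ is small. This proves the claim.

Put $\Delta_k=\Delta(cE^2+gk)$. By the claim, the mean over $E$ of
\begin{equation}\label{disc}
\sum_{|k|\le N/g}\frac{|\Delta_k|}{g^2+g|k|}
\end{equation}
is $O_\prec(g^{-1/2})$. So \eqref{disc} is at most $g^{-1/4}$ outside a vanishing proportion of energies.

Let $z$ be as in (R3). For $d_j=O(N)$ we have $cE_j^2-cE^2=d_j+o(1)$. We insert the partition of unity and replace $d_j$ by $gk$ in the $k$-th term. By \eqref{sums},
\[
\sum_{j\text{ near}}\frac1{d_j-z}=\sum_{|k|\le N/g}\frac{g+\Delta_k}{gk-z}+O_\prec\Big(\frac g{\Im z}+\frac gN\Big).
\]
Since $|gk-z|^{-1}\lesssim g^{1/10}(g^2+g|k|)^{-1}$, the $\Delta_k$ contribute $O(g^{-3/20})$. The rest is a Riemann sum, with error $O(g/\Im z)$, for $\int_{-N}^N(s-z)^{-1}ds=i\pi+O(|z|/N)$. This gives (R3).

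\section{Proof of Lemma \ref{sine}}\label{appB}
Let $a_j$ be the eigenvalues of $A$ and put $\phi(z)=z^2/2t+\sum_j\log(z-a_j)$. By the formula of Br\'ezin--Hikami and Johansson \cite{BH,Jo}, the eigenvalues of $A+h$ form a determinantal process with kernel
\[
\mathcal K(x,y)=\frac1{(2\pi i)^2t}\int_\ell dw\oint_{\mathcal C}dz\,\frac{e^{\phi(w)-\phi(z)+(xz-yw)/t}}{w-z}.
\]
Here $\mathcal C$ encircles the $a_j$ counterclockwise, and $\ell$ is an upward vertical line to the right of $\mathcal C$. It suffices to show that $\mathcal K\to K_{\sin}$ locally uniformly.

By Vitali's theorem, $\phi'(t\zeta)\to\zeta-i\pi$ locally uniformly in the upper half plane. So $\phi$ has a critical point $z_0=u_0+iv_0=t(i\pi+o(1))$. We have
\begin{equation}\label{imphi}
\Im\phi'(u+iv)=v\Big(\frac1t-\sum_j\frac1{(u-a_j)^2+v^2}\Big).
\end{equation}
Let $v(u)$ be the infimum of those $v>0$ for which the bracket is positive. By \cite{Bi}, $v(u)$ is continuous, and the real function $u\mapsto\phi'(u+iv(u))$ is increasing. This function is the derivative of $u\mapsto\Re\phi(u+iv(u))$.

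We take for $\mathcal C$ the boundary of $\{u+iv:|v|<v(u)\}$. Its length is at most a power of $t$, because $v(u)\le\sqrt{dt}$, $v(u)$ vanishes at distance $\sqrt{dt}$ from the $a_j$, and it takes each positive value at most $2d$ times. For $|u-u_0|\le t$ its upper part is a graph of slope $o(1)$ through $z_0$, on which $\phi''=(1+o(1))/t$. Together with the monotonicity above, this gives
\[
\Re\phi(u\pm iv(u))-\Re\phi(z_0)\ge c\min\{(u-u_0)^2/t,\,|u-u_0|\}.
\]
The bracket in \eqref{imphi} increases with $v>0$. So in the same way
\[
\Re\phi(u_0\pm iv)-\Re\phi(z_0)\le-c\min\{(v-v_0)^2/t,\,|v-v_0|\},\qquad v>0 .
\]

We now move $\ell$ to the line $\Re w=u_0$. By the last two estimates, for bounded $x$ and $y$ the double integral is at most
\[
\frac Ct\iint_{\R^2}\frac{e^{-c(u^2+v^2)/t}}{\sqrt{u^2+v^2}}\,du\,dv+t^Ce^{-ct}=O(t^{-1/2}).
\]
The residue at $w=z$ contributes
\[
\frac1{2\pi it}\int_{\overline{z_0}}^{z_0}e^{(x-y)z/t}\,dz
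=e^{(x-y)u_0/t}\,\frac{\sin((x-y)v_0/t)}{\pi(x-y)},
\]
which tends to $K_{\sin}(x,y)$ locally uniformly. \qed

\end{document}
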